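\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Some transcendental volumes on $\overline{M}_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit big divisor on $\Mbar_{0,8}$ whose volume is a polynomial of degree six in $\pi$ with rational coefficients, and which has no Zariski decomposition on any birational model. We deduce that for all $n\geq 8$, in every characteristic, the moduli space $\Mbar_{0,n}$ carries a big divisor with transcendental volume and no such decomposition. In characteristic zero the bound $8$ is optimal.
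\end{abstract}
\maketitle

\section{Introduction}

Throughout, the ground field $k$ is algebraically closed, and its characteristic is arbitrary unless we say otherwise. Hu and Keel \cite{HK} asked whether the moduli space $\Mbar_{0,n}$ has a finitely generated Cox ring. In characteristic $0$, a negative answer was given by Castravet and Tevelev \cite{CT} for $n\geq 134$, by Gonz\'alez and Karu \cite{GK} for $n\geq 13$, and by Hausen, Keicher and Laface \cite{HKL} for $n\geq 10$. Each of these proofs rests on one nef divisor on a surface that fails to be semiample. Later the pseudoeffective cone was shown to be non-polyhedral, by Castravet, Laface, Tevelev and Ugaglia \cite{CLTU} for $n\geq 10$, by Mullane \cite{Mullane} for $n\geq 8$, and by Braun \cite{Braun} for $n=7$. Braun's result holds in all characteristics, so with \cite{Castravet} it shows that the Cox ring is finitely generated exactly when $n\leq 6$.

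A non-polyhedral cone does not force any individual divisor to behave badly. We study two consequences of finite generation for a single big divisor: its volume is rational, and it has a Zariski decomposition on a birational model. Both hold for every big divisor on a surface, including those used in \cite{CT,GK,HKL}. We show that both fail from eight points on.

\begin{theorem}\label{thm-moduli}
For every $n\geq 8$ there is a big divisor on $\Mbar_{0,n}$ whose volume is transcendental and which has no Zariski decomposition on any birational model. In particular, its section ring is not finitely generated.
\end{theorem}

In characteristic $0$ the range of $n$ cannot be enlarged, because for $n\leq 7$ every section ring is finitely generated (Proposition~\ref{prop-seven}). In positive characteristic we do not decide the case $n=7$.

Recall that the volume of a divisor $D$ on a smooth projective variety $X$ is
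\[ \vol(D)=\limsup_{m\to\infty}\frac{h^0(X,mD)}{m^{\dim X}/(\dim X)!},\]
and that $D$ is big if $\vol(D)>0$. A \emph{Zariski decomposition on a birational model} consists of a birational morphism $\phi\colon Y\to X$ from a normal projective variety and an equality $\phi^*D=D^++D^-$ of $\RR$-Cartier $\RR$-divisors. Here $D^+$ is nef, $D^-$ is effective, and $H^0(Y,\lfloor mD^+\rfloor)=H^0(X,mD)$ for all $m>0$. Irrational volumes go back to Cutkosky \cite{Cutkosky}. Nakayama \cite{Nakayama} found big divisors with no Zariski decomposition, K\"uronya, Lozovanu and Maclean \cite{KLM} found transcendental volumes, and Borntr\"ager and Nickel \cite{BN} realized $\pi$ as a volume. Those examples are built from bundles over abelian varieties. Zeta values also occur in the work of Burgos Gil, Kramer and K\"uhn \cite{BKK} on b-divisors on the universal elliptic curve.

To define our divisor, label eight points as four pairs $p_i,q_i$, $1\leq i\leq 4$. Write $\delta_I=\delta_{I^c}$ for the boundary divisors of $\Mbar_{0,8}$, and set $T_i=\delta_{\{p_i,q_i\}}$. With $r_i$ ranging over $\{p_i,q_i\}$, put
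\begin{align*}
E&=\sum_{r_2,r_4}\delta_{\{p_1,q_1,r_2,r_4\}}+\sum_{r_1,r_3}\delta_{\{p_2,q_2,r_1,r_3\}},\\
E'&=\sum_{r_3}\delta_{\{p_1,q_1,r_3\}}+\sum_{r_4}\delta_{\{p_2,q_2,r_4\}}.
\end{align*}
Let $E''$ be the sum of all the other boundary divisors $\delta_I$ with $|I|\in\{3,4\}$, and let
\[ D=5T_1+5T_2+4T_3+5T_4+E+E'+10E''.\]

\begin{theorem}\label{thm-volume}
The divisor $D$ is big, and
\[ \vol(D)+20\pi^2+\frac{2}{9}\pi^4+\frac{4}{2835}\pi^6\in\QQ.\]
\end{theorem}

For positive integers $\lambda_1,\lambda_2$, let $v_{\lambda_1,\lambda_2}$ be the monomial valuation at the generic point of $T_1\cap T_2$ that gives weight $\lambda_i$ to a local equation of $T_i$. The asymptotic order of vanishing of $D$ along a valuation $v$ is
\[ v(\|D\|)=\lim_{m\to\infty}\frac1m\min\{v(D') : D'\in|mD|\}.\]
The term $1/r$ in the next formula is what rules out a Zariski decomposition.

\begin{theorem}\label{thm-order}
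For every integer $r\geq 3$,
\[ v_{r-2,\,r+1}(\|D\|)=4r-2-\frac1r.\]
\end{theorem}

The geometry behind both formulas is classical. An ordered pair of distinct points of $\PP^1$ is a point of the complexified sphere, so four pairs form a spherical quadrilateral. Quadrilaterals with given side lengths move in a curve of genus one, and folding along the two diagonals gives two involutions of this curve. For plane quadrilaterals this is due to Darboux \cite{Darboux}; see also \cite{Izmestiev}. We filter the sections of $mD$ by their orders along $T_1$ and $T_2$, as in the theory of Okounkov bodies \cite{LM}, and compute the graded pieces by folding. The volume becomes a sum over an infinite dihedral group.

\begin{remark}
The series $\sum_m h^0(mD)z^m$ has integer coefficients and radius of convergence $1$. It is not a rational function, since $\vol(D)$ is irrational. By the P\'olya--Carlson theorem it has the unit circle as a natural boundary.
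\end{remark}

\section{Proof of Theorem~\ref{thm-volume}}

We first give the main argument. It relies on three lemmas, which are proved at the end of the section. For a real number $s$ we write $s_+=\max(s,0)$.

\subsection{Sections as polynomials}
Regard $p_i,q_i$ as vectors in $k^2$, and write $[pq]$ for the determinant. For $d\in\ZZ^4$, let $A_d$ be the space of $SL_2$-invariant polynomials of degree $d_i$ in each of $p_i$ and $q_i$. Then $A=\bigoplus_d A_d$ is a finitely generated domain of dimension $9$, spanned by products of brackets. It contains
\[ t_i=[p_iq_i],\qquad x_{ij}=[p_ip_j][q_iq_j],\qquad x_{ij}-t_it_j=[p_iq_j][q_ip_j].\]
Put $t^d=\prod_i t_i^{d_i}$. For $f\in A_d$, the quotient $f/t^d$ is a rational function on $\Mbar_{0,8}$, and
\begin{equation}\label{eq-ord}
\ord_{\delta_I}(f/t^d)=\mult_I(f)-\sum_{\{p_i,q_i\}\subset I}d_i .
\end{equation}
Here $\mult_I$ is the multiplicity along the diagonal of $(\PP^1)^8$ where the points of $I$ coincide. A regular function on $M_{0,8}$ has the form $f/t^d$ exactly when its poles along the divisors $\delta_I$ with $|I|=2$ are bounded by $\sum d_iT_i$. Thus $R_m=H^0(\Mbar_{0,8},mD)$ is a subspace of $A_{(5m,5m,4m,5m)}$. By \eqref{eq-ord} it is cut out by the conditions along $E$ and $E'$ alone.

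Let $P\subset A$ be the subring generated by the $t_i$ and the $x_{ij}$. Set
\[ x=x_{13},\quad y=x_{24},\quad \sigma_1=x(x-t_1t_3),\quad \sigma_2=y(y-t_2t_4),\]
and let $B$ be the polynomial ring in $t_1,\dots,t_4,x_{12},x_{23},x_{34},x_{14}$. The matrix $(2x_{ij}-t_it_j)$ is the Gram matrix of the four vectors $p_iq_i$ for an invariant form on the three-dimensional space of binary quadrics. Its determinant therefore vanishes. Expanded over $\ZZ$, this determinant is $16\Delta$, where
\[ \Delta=\sigma_1\sigma_2-\alpha xy-\beta x-\gamma y+\eta \]
and, with $w=x_{12}x_{34}-x_{23}x_{14}$,
\begin{align*}
\alpha&=2x_{12}x_{34}+2x_{23}x_{14}-t_1t_2x_{34}-t_3t_4x_{12}-t_2t_3x_{14}-t_1t_4x_{23}+t_1t_2t_3t_4,\\
\beta&=(t_4x_{12}-t_2x_{14})(t_4x_{23}-t_2x_{34}),\\
\gamma&=(t_3x_{12}-t_1x_{23})(t_3x_{14}-t_1x_{34}),\\
\eta&=w\,(w-t_1t_2x_{34}-t_3t_4x_{12}+t_2t_3x_{14}+t_1t_4x_{23}).
\end{align*}
So $\Delta=0$ holds in every characteristic. Lemma~\ref{lem-ring} shows that $P=B[x,y]/(\Delta)$. We use a bar for reduction modulo $(t_1,t_2)$. Note that
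\begin{equation}\label{eq-coprime}
\bar\eta=w(w-t_3t_4x_{12})\ \text{ is coprime to }\ \bar\beta=t_4^2x_{12}x_{23}\ \text{ and to }\ \bar\gamma=t_3^2x_{12}x_{14}.
\end{equation}

As a form of bidegree $(2,2)$ in $x$ and $y$, the polynomial $\Delta$ defines a family of curves $C\subset\PP^1\times\PP^1\times\Spec B$. The coefficient of $x^2y^2$ is $1$. Hence $C$ is flat over $B$, and the Cartier divisors $Z_1=\{x=\infty\}$ and $Z_2=\{y=\infty\}$ on $C$ are disjoint, and finite and flat over $B$. For $e\in\ZZ^2$ let
\[ L(e)=H^0(C,e_1Z_1+e_2Z_2)\subset P .\]
Define $\bar L(e)\subset\bar P$ in the same way, using the restricted family $\bar C$ over $\bar B$. These modules are $\ZZ^4$-graded, and we put $h(e,d)=\dim\bar L(e)_d$.

By Lemma~\ref{lem-sections}, it is enough to find the growth of the spaces $V_m=R_m\cap P$, and
\begin{equation}\label{eq-V}
V_m=L(m,m)_{(5m,5m,4m,5m)}\cap(t_1,x)^{4m}\cap(t_2,y)^{4m}.
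\end{equation}

\subsection{The volume as an integral}
Write $\nu=e_1+e_2$. By Lemma~\ref{lem-fold}, the function $h$ vanishes for $\nu<0$ and is invariant under the two linear involutions
\begin{equation}\label{eq-tau}
\begin{aligned}
\tau_1(e,d)&=\big((-e_1,\ e_2+2e_1),\ d+2e_1(0,1,0,1)\big),\\
\tau_2(e,d)&=\big((e_1+2e_2,\ -e_2),\ d+2e_2(1,0,1,0)\big).
\end{aligned}
\end{equation}
Both preserve the five quantities
\begin{equation}\label{eq-inv}
\nu,\qquad d_3-d_1,\qquad d_4-d_2,\qquad d_2-d_1-e_2,\qquad 2\nu d_1-e_1^2 .
\end{equation}
They act on $e_1$ as the reflections in $0$ and in $\nu$. Call $e\in\RR^2$ \emph{regular} if $\nu>0$ and $e_1\notin\nu\ZZ$. In that case the orbit of $(e,d)$ contains a unique point $(e',d')$ with $e_1',e_2'>0$, which we call its \emph{reduced form}.

For $e_1,e_2\geq1$, Lemma~\ref{lem-fold}(1) gives a monomial basis of $\bar L(e)_d$, which we now count. Let $s$ be the exponent of $x$ minus the exponent of $y$. Each integer $s$ with $-e_2<s<e_1$ comes from two pairs of exponents. Once the exponent $z$ of $x_{12}$ is chosen, the exponents of $x_{14}$ and $x_{23}$ are determined by $d_1$ and $d_2$. What remains is a monomial in $t_3,t_4,x_{34}$ of degree $(0,0,u_3,u_4)$, where
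\[ u_3=d_3-d_2-s+z,\qquad u_4=d_4-d_1+s+z .\]
There are $(\min(u_3,u_4)+1)_+$ of these. Accordingly, for real $(e,d)$ with $e_1,e_2>0$, define
\begin{equation}\label{eq-H}
H(e,d)=2\iint \min(u_3,u_4)_+\,ds\,dz,
\end{equation}
with the integral taken over
\[ -e_2\leq s\leq e_1,\qquad 0\leq z\leq\min\big(d_1-s_+,\ d_2-(-s)_+\big).\]
Put $H(e,d)=H(e',d')$ for regular $e$, and $H=0$ for $\nu<0$. In either case $h(e_m,d_m)/m^3\to H(e,d)$ whenever $(e_m,d_m)/m\to(e,d)$.

By Lemma~\ref{lem-ring}, $P$ is free over $k[t_1,t_2,x,y]$. Choose a graded vector space complement $Q$ to the ideal $(t_1,t_2)$. Every $f\in P$ has a unique expansion $\sum t_1^at_2^bf_{ab}$ with $f_{ab}\in Q$. A \emph{corner} of $f$ is an exponent $(a,b)$ with $f_{ab}\neq0$ that is minimal for the componentwise order. The corners, and the classes $\bar f_{ab}\in\bar P$ at the corners, do not depend on $Q$. For integers $a,b,i,j\geq0$ set
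\begin{equation}\label{eq-ed}
\begin{aligned}
e&=(m-2i+j,\ m+i-2j),\\
d&=(5m-a-2i,\ 5m-b-2j,\ 4m-2i,\ 5m-2j).
\end{aligned}
\end{equation}

Let $(a,b)$ be a corner of $f\in V_m$. If we take $Q$ to be spanned by the monomials not divisible by $t_1$, $t_2$ or $x^2y^2$, then Lemma~\ref{lem-fold}(1) gives $\bar f_{ab}\in\bar L(m,m)$. If we take $Q$ to be a free $k[x,y]$-module, then \eqref{eq-V} shows that $x^{(4m-a)_+}y^{(4m-b)_+}$ divides $\bar f_{ab}$. By Lemma~\ref{lem-fold}(3),
\begin{equation}\label{eq-upper}
\bar f_{ab}\in x^{2i}y^{2j}\,\bar L(e)_d\qquad\text{for }\ i=\lfloor(2m-a/2)_+\rfloor,\ \ j=\lfloor(2m-b/2)_+\rfloor .
\end{equation}
Conversely, $\sigma_1\in L(2,-1)\cap(t_1,x)^2$ and $\sigma_2\in L(-1,2)\cap(t_2,y)^2$, so
\begin{equation}\label{eq-lower}
t_1^at_2^b\sigma_1^i\sigma_2^j\,L(e)_d\subset V_m\qquad\text{for }\ i=\lceil(2m-a/2)_+\rceil,\ \ j=\lceil(2m-b/2)_+\rceil .
\end{equation}
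Moreover, $L(e)\to\bar L(e)$ is onto when $e$ is regular, by Lemma~\ref{lem-fold}(2).

Filter $V_m$ by the lexicographically smallest exponent $(a,b)$, which is a corner. The dimension of the graded piece at $(a,b)$ is at most the value of $h$ given by \eqref{eq-upper}. It is at least the value given by \eqref{eq-lower}, if $e$ is regular there. All these values are $O(m^3)$, uniformly, by the monomial basis of $\bar P$. Dominated convergence gives
\begin{equation}\label{eq-integral}
\lim_{m\to\infty}\frac{\dim V_m}{m^5}=J:=\int_0^5\!\!\int_0^5H(e,d)\,da\,db .
\end{equation}
In this integral $i=(2-a/2)_+$, $j=(2-b/2)_+$, and $(e,d)$ is given by \eqref{eq-ed} with $m=1$. Outside a set of measure zero, either $e$ is regular or $\nu<0$. The computation below shows that $J>0$. By Lemma~\ref{lem-sections}, $D$ is then big and $\vol(D)=240J$.

\subsection{Evaluating the integral}\label{sec-eval}
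We have
\[ \nu=2-i-j,\qquad e_1+\nu=3-3i,\qquad e_1-2\nu=3j-3.\]
Where $i,j\leq1$ we have $-\nu\leq e_1\leq2\nu$, so at most one involution is needed to reach the reduced form. By \eqref{eq-H}, this region contributes twice the volume of a finite union of rational polytopes in $\RR^5$, which is a rational number.

The rest of the region $\nu>0$ consists of the part $j>1$ and its mirror image under $a\leftrightarrow b$. Take a point with $j>1$ and $e$ regular. Since $e_1>2\nu$, there is a unique integer $r\neq0,-1$ with $e_1=|2r\nu+e_1'|$. We say that the point lies in \emph{chamber $r$}. The last invariant in \eqref{eq-inv} gives
\begin{equation}\label{eq-d1}
d_1'=d_1-c\,e_1'-c'e_2',\qquad c=2r(r+1),\quad c'=2r^2 .
\end{equation}
The function $H$ is unchanged when we exchange the indices $1\leftrightarrow2$ and $3\leftrightarrow4$. So its value at the mirror point is obtained by replacing $(d_3,d_4)=(4-2i,5-2j)$ with $(5-2i,4-2j)$. Both values vanish unless $d_1'>0$. If $d_1'>0$, then $d_1\leq1$ gives
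\[ 3-3i=(|2r+1|+1)e_1'+(2|r|+1)e_2'\leq\tfrac32(c\,e_1'+c'e_2')<\tfrac32 .\]
It follows that $\frac12<i<1<j<\frac32$ and $d_1=d_2=1$. By the same estimate, every $e_1',e_2'>0$ with $c\,e_1'+c'e_2'<1$ comes from a point of chamber $r$. On this set $da\,db=\frac43\,de_1'\,de_2'$.

Now apply \eqref{eq-H} to $(e',d')$. By \eqref{eq-inv}, $d_2'-e_2'-d_1'=-e_2>0$, so the upper limit for $z$ is $d_1'-s_+$. The quantity $\theta=d_2'-d_1'+s$ ranges over $[-e_2,e_1]$. Marking the mirror point with a star, we have
\begin{align*}
u_3&=3-2i-\theta+z, & u_4&=4-2j+\theta+z,\\
u_3^*&=4-2i-\theta+z, & u_4^*&=3-2j+\theta+z .
\end{align*}
The bounds on $\theta$ give
\[ u_3\geq2-j,\qquad u_4-u_3\geq2j-1,\qquad u_4^*\geq3-2j,\qquad u_3^*-u_4^*\geq2i-1,\]
and all four right-hand sides are positive. The two integrands therefore add up to
\[ u_3+u_4^*=2(1+\nu+z).\]

We integrate this over $e_1',e_2',s,z$. For $s\geq0$ use the coordinates $z,s,e_1'-s,e_2'$, and for $s\leq0$ use $z,e_1',-s,e_2'+s$. In both cases the four coordinates have sum $\nu+z$. The domain is a simplex
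\[ z_0,\dots,z_3\geq0,\qquad z_0+c_1z_1+c_2z_2+c_3z_3\leq1,\]
with $(c_1,c_2,c_3)=(c+1,c,c')$ in the first case and $(c,c',c')$ in the second. The integral of $1+z_0+\dots+z_3$ over this simplex is $S(c_1,c_2,c_3)/120$, where
\[ S(c_1,c_2,c_3)=\frac{1}{c_1c_2c_3}\Big(6+\frac1{c_1}+\frac1{c_2}+\frac1{c_3}\Big).\]
So chamber $r$ and its mirror image together contribute
\[ \frac{32}{3}\big(S(c+1,c,c')+S(c,c',c')\big)\]
to $240J$.

Pair $r\geq1$ with $-1-r$, and put $N=r(r+1)$. For both chambers $c=2N$, and the two values of $c'$ have sum $4N+2$ and product $4N^2$. The two terms $S(c+1,c,c')$ and the two terms $S(c,c',c')$ add up to
\[ \frac1{16}\Big(\frac{24}{N^3}+\frac6{N^4}+\frac2{N^5}\Big)
\quad\text{and}\quad
\frac1{16}\Big(\frac{24}{N^3}+\frac{54}{N^4}+\frac{34}{N^5}+\frac{13}{N^6}+\frac2{N^7}\Big),\]
respectively. Hence, modulo $\QQ$,
\[ \vol(D)\equiv\frac23\sum_{r\geq1}\Big(\frac{48}{N^3}+\frac{60}{N^4}+\frac{36}{N^5}+\frac{13}{N^6}+\frac2{N^7}\Big).\]
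The summand has the partial fraction expansion $\sum_{l=1}^7\kappa_l\big(r^{-l}+(-1-r)^{-l}\big)$, with
\[ (\kappa_1,\dots,\kappa_7)=(180,\,-90,\,40,\,-15,\,14,\,-1,\,2).\]
The terms with $l$ odd telescope, and the series equals $342-180\zeta(2)-30\zeta(4)-2\zeta(6)$. Substituting $\zeta(2)=\pi^2/6$, $\zeta(4)=\pi^4/90$ and $\zeta(6)=\pi^6/945$ proves the theorem. \qed

\subsection{The three lemmas}
Let $\epsilon$ be the involution of $A$ given by $(p_i,q_i)\mapsto(q_i,-p_i)$ for all $i$. It fixes every element of $P$. On $\Mbar_{0,8}$ it is a nontrivial automorphism that preserves $D$.

\begin{lemma}\label{lem-ring}
The following hold.
\begin{enumerate}
\item The ring $A$ is finite over $P$, and $P$ has the same fraction field as $A^\epsilon$.
\item We have $P=B[x,y]/(\Delta)$, and this ring is free over $k[t_1,t_2,x,y]$.
\item The ideals $(t_1,t_2)$, $(t_1,x)$ and $(t_2,y)$ of $P$ are prime. They consist of the elements vanishing on the diagonals $\{p_1=q_1,\ p_2=q_2\}$, $\{p_1=q_1=r_3\}$ and $\{p_2=q_2=r_4\}$, respectively.
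\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that all $t_i$ and $x_{ij}$ vanish at a point of $(k^2)^8$. Then the vectors in the pairs with $p_i,q_i$ both nonzero are all proportional. So every homogeneous element of $A$ of nonzero degree vanishes at the point, and Hilbert's criterion shows that $A$ is finite over $P$.

For the fraction fields, it is enough to show that $k(M_{0,8})$ has degree at most $2$ over the field $K$ generated by the cross-ratios $x_{ij}/t_it_j$. Normalize $p_1=0$, $q_1=\infty$, $p_2=1$. The cross-ratios with $i=1$ show that $\rho_j=q_j/p_j$ lies in $K$ for $j\geq2$. The others then show that
\[ \rho_ip_i/p_j+\rho_jp_j/p_i\in K\qquad(2\leq i<j\leq4).\]
The pair $(2,3)$ gives a quadratic equation for $p_3$. The other two pairs give independent linear equations for $p_4$ and $1/p_4$ over $K(p_3)$.

(2) Modulo $(t_1,t_2,x)$ the polynomial $\Delta$ becomes $\bar\eta-\bar\gamma y$, which is irreducible by \eqref{eq-coprime}. As $\Delta$ is homogeneous for a positive grading, it is irreducible modulo any subset of $\{t_1,t_2,x\}$. The same holds for $\{t_1,t_2,y\}$. Since $\dim P=9$ by (1), $\Delta$ generates the ideal of relations. Since $\bar\eta\neq0$, the elements $t_1,t_2,x,y$ form a homogeneous regular sequence in $P$, and freeness follows.

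(3) By the proof of (2), each of the three ideals is prime, with quotient of dimension $7$. Each lies in the ideal $\mathfrak q\subset A$ of the corresponding diagonal. A general configuration on that diagonal is stable for equal weights and has three moduli. The elements $t_3,t_4,x_{14},x_{23}$ do not vanish on it and have independent degrees. Thus $\dim A/\mathfrak q=7$. By finiteness $P/(\mathfrak q\cap P)$ also has dimension $7$, so the two prime ideals agree.
\end{proof}

\begin{lemma}\label{lem-sections}
The space $V_m=R_m\cap P$ is given by \eqref{eq-V}. Suppose that $\dim V_m/m^5$ tends to a limit $J>0$. Then there are $m_0$ and a nonzero $g\in V_{m_0}$ with $gR_m^\epsilon\subset V_{m+m_0}$ for all $m$, and $\dim R_m/m^5\to2J$.
\end{lemma}

\begin{proof}
Let $f\in P_d$ with $d=(5m,5m,4m,5m)$. By \eqref{eq-ord}, the condition along $\delta_I$ for $I=\{p_1,q_1,r_3\}$ is $\mult_I(f)\geq4m$. At a general point of this diagonal, $t_1$ and $x$ are coordinates in the normal directions. Together with Lemma~\ref{lem-ring}(3), this shows that $\mult_I$ is the $(t_1,x)$-adic order on $P$. The other two components of $E'$ give $(t_2,y)$ in the same way.

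Next let $I=\{p_1,q_1,r_2,r_4\}$. The four cross-ratios $x_{ij}/t_it_j$ with $ij=12,14,23,34$ restrict to coordinates on $\delta_I=\Mbar_{0,5}\times\Mbar_{0,5}$. So $\ord_{\delta_I}$ is trivial on the field they generate. Over this field, consider the curve $\Delta=0$ in the coordinates $x/t_1t_3$ and $y/t_2t_4$. Along $\delta_I$ the first coordinate has a simple pole. The second equals $0$ if $(r_2,r_4)$ is $(p_2,p_4)$ or $(q_2,q_4)$, and equals $1$ otherwise. On the curve, $Z_1$ consists of the two smooth points $(\infty,0)$ and $(\infty,1)$, each with local parameter $t_1t_3/x$. Hence the four conditions $\ord_{\delta_I}(f/t^d)\geq-m$ say that $f$ has a pole of order at most $m$ at the generic points of $Z_1$. The other four components of $E$ correspond to $Z_2$. Since $C$ is Cohen--Macaulay, these eight conditions mean that $f\in L(m,m)$. This proves \eqref{eq-V}.

If $J>0$, then $D$ is big. By Lemma~\ref{lem-ring}(1), there is a nonzero homogeneous $g_0\in P$ with $g_0A^\epsilon\subset P$. By Kodaira's lemma, some nonzero $g_1\in R_{m_1}$ is divisible by $g_0$ in $A$. Then $g=g_1\epsilon(g_1)$ has the required property. As $V_m\subset R_m^\epsilon$, we get $\dim R_m^\epsilon/m^5\to J$. Bigness also gives some $g_2\in R_{m_2}$ with $\epsilon(g_2)\neq g_2$. There are injections
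\[ R_m^\epsilon\oplus g_2R_{m-m_2}^\epsilon\hookrightarrow R_m\hookrightarrow R_m^\epsilon\oplus R_{m+m_2}^\epsilon ,\]
where the second sends $f$ to $\big(f+\epsilon(f),\ g_2f+\epsilon(g_2f)\big)$. The last assertion follows.
\end{proof}

\begin{lemma}\label{lem-fold}
Let $e\in\ZZ^2$.
\begin{enumerate}
\item If $e_1,e_2\geq1$, the monomials $x^{\mu_1}y^{\mu_2}$ with $0\leq\mu_1\leq e_1$, $0\leq\mu_2\leq e_2$ and $\min(\mu_1,\mu_2)\leq1$ form a basis of $L(e)$ over $B$, and of $\bar L(e)$ over $\bar B$. If $e_1+e_2<0$, then $\bar L(e)=0$.
\item The function $h$ is invariant under $\tau_1$ and $\tau_2$. If $e$ is regular, then $L(e)\to\bar L(e)$ is surjective.
\item We have $\sigma_1\in L(2,-1)$ and $\sigma_2\in L(-1,2)$. If $f\in\bar P$ and $x^{2i}y^{2j}f\in\bar L(e)$, then $f\in\bar L(e_1-2i+j,\ e_2+i-2j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $e_1,e_2\geq1$, the group $H^1(\PP^1\times\PP^1,\cO(e_1-2,e_2-2))$ vanishes. So every section comes from a polynomial of bidegree at most $e$, and division by $\Delta$ gives the stated basis. The generic fibre of $\bar C$ is an integral curve, on which $e_1Z_1+e_2Z_2$ has degree $2(e_1+e_2)$. This gives the second assertion.

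(2) Let $W\subset\Spec B$ be the set over which the fibre of $C$ contains a line of one of the two rulings. It is a closed cone. Over $\bar B$ the only possible lines are $x=0$ and $y=0$, so
\[ W\cap\Spec\bar B=\{\bar\gamma=\bar\eta=0\}\cup\{\bar\beta=\bar\eta=0\}.\]
By \eqref{eq-coprime} this has codimension $2$ in $\Spec\bar B$. Hence $W$ has codimension at least $2$ in $\Spec B$. As $C$ and $\bar C$ are flat and Cohen--Macaulay, removing $W$ changes neither $L(e)$ nor $\bar L(e)$.

Away from $W$, the projection of $C$ to the $x$-line is finite and flat of degree $2$. Let $\iota$ be its canonical involution, given on functions by $f\mapsto\operatorname{tr}(f)-f$. It commutes with base change and preserves the $\ZZ^4$-grading. The norm of $Z_2$ is cut out by the coefficient of $y^2$ in $\Delta$, which is $\sigma_1$. Therefore
\[ \iota^*Z_1=Z_1,\qquad \operatorname{div}(\sigma_1)=Z_2+\iota^*Z_2-2Z_1 .\]
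So $f\mapsto\sigma_1^{e_2}\,\iota^*f$ is an isomorphism $L(e)\to L(e_1+2e_2,-e_2)$ that raises degrees by $2e_2(1,0,1,0)$. The same formula works on $\bar C$, compatibly with restriction. This proves invariance under $\tau_2$, and the other projection gives $\tau_1$. For regular $e$, these isomorphisms reduce the surjectivity to the case $e_1,e_2\geq1$, where it follows from (1).

(3) The element $\sigma_1$ is the image of $1\in L(0,1)$ under the isomorphism above, and similarly for $\sigma_2$. On $\bar C$ we have
\[ x^2y=\bar\gamma+\bar\alpha x+(\bar\beta x-\bar\eta)/y .\]
Both $x$ and $1/y$ vanish at the generic point of $Z_2\cap\bar C$, so $x^2y$ is a unit there. Thus $x^{2i}y^{2j}$ is a unit times $y^{2j-i}$ at that point. Likewise, it is a unit times $x^{2i-j}$ at the generic point of $Z_1\cap\bar C$. The claim follows because $\bar C$ is Cohen--Macaulay.
\end{proof}

\section{Proof of Theorem~\ref{thm-order}}

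Fix $r\geq3$, and write $v=v_{r-2,r+1}$ and $\ell=4r-2-1/r$. For $f\in R_m$, let $v(f)$ be the value of $v$ on the corresponding member of $|mD|$. Near a general point of $T_1\cap T_2$, the divisors $T_1$ and $T_2$ are given by $t_1$ and $t_2$. By Lemma~\ref{lem-ring}(3), homogeneous elements of $P$ outside $(t_1,t_2)$ do not vanish there.

We begin with the lower bound. Let $(a,b)$ be a corner of a nonzero $f\in V_m$, and let $i,j,e,d$ be as in \eqref{eq-upper}. Then $h(e,d)>0$. So $h$ is also positive at $(\tau_1\tau_2)^r(e,d)$, and the first degree of this point must be non-negative. By \eqref{eq-tau}, this says that
\[ d_1-2re_1+2r^2\nu\geq0 .\]
Substituting $d_1\leq m+1$, $e_1=m-2i+j$ and $\nu=2m-i-j$ gives
\[ 2r(r-2)\,i+2r(r+1)\,j\leq(4r^2-2r+1)m+1 .\]
Since $2i\geq4m-a-1$ and $2j\geq4m-b-1$, we obtain
\[ (r-2)a+(r+1)b\geq\ell m-2r .\]
This holds at every corner, so $v(f)\geq\ell m-2r$.

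For an arbitrary nonzero $f\in R_m$, apply this bound to $gf\epsilon(f)\in V_{2m+m_0}$, with $g$ as in Lemma~\ref{lem-sections}. The valuation $v$ is $\epsilon$-invariant, so $v(f)\geq\ell m-O(1)$. Hence $v(\|D\|)\geq\ell$.

For the upper bound, take a real point $(a,b)$ of chamber $r$ with $d_1'>0$. We saw in Section~\ref{sec-eval} that $H(e,d)>0$ there, and that $d_1'$ can be made arbitrarily small. Choose integers with $(a_m,b_m)/m\to(a,b)$. For large $m$, \eqref{eq-lower} and Lemma~\ref{lem-fold}(2) give a section $t_1^{a_m}t_2^{b_m}f_m\in V_m$ with $\bar f_m\neq0$. Therefore
\[ v(\|D\|)\leq(r-2)a+(r+1)b .\]
In chamber $r$ we have $e_1'=e_1-2r\nu$, and \eqref{eq-d1} becomes
\[ d_1'=1-2re_1+2r^2\nu=r\big((r-2)a+(r+1)b-\ell\big).\]
Letting $d_1'$ tend to $0$ gives $v(\|D\|)\leq\ell$. \qed

\section{The moduli space $\Mbar_{0,n}$}

It remains to pass from eight points to any number. For smaller $n$ we record a direct consequence of the following theorem of Birkar, Cascini, Hacon and McKernan \cite[Corollary 1.1.2]{BCHM}: in characteristic $0$, the log canonical ring of a projective Kawamata log terminal pair with rational boundary is finitely generated.

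\begin{proposition}\label{prop-seven}
Let $k$ have characteristic $0$ and let $n\leq7$. Then every divisor on $\Mbar_{0,n}$ has a finitely generated section ring. In particular, every big divisor has rational volume and a Zariski decomposition on a birational model.
\end{proposition}

\begin{proof}
Pullback along a forgetful map preserves section rings, so we may take $n=7$. Let $\Theta$ be the sum of the divisors $\delta_I$ with $|I|=2$. It has simple normal crossings, and $\Theta\sim-3K_{\Mbar_{0,7}}$ (see \cite[Section 2]{Braun}). Let $G$ be an effective divisor. For small rational $\varepsilon>0$, the pair $(\Mbar_{0,7},\frac13\Theta+\varepsilon G)$ is Kawamata log terminal, and its log canonical divisor is $\QQ$-linearly equivalent to $\varepsilon G$. Finite generation of a section ring can be checked on any Veronese subring, so it holds for every divisor with an effective multiple. All other divisors have section ring $k$. For a big divisor, resolving the base ideal of a sufficiently divisible multiple now gives a Zariski decomposition with rational coefficients.
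\end{proof}

\subsection{Proof of Theorem~\ref{thm-moduli}}
Let $n\geq8$. The forgetful map, together with the cross-ratios of $p_1,q_1,p_2$ with each additional point, defines a birational morphism
\[ \Mbar_{0,n}\to\Mbar_{0,8}\times(\PP^1)^{n-8}.\]
Let $D_n$ be a divisor in the class of the pullback of $\cO(D)\boxtimes\cO(1,\dots,1)$. Then $h^0(mD_n)=(m+1)^{n-8}h^0(mD)$, so
\[ \vol(D_n)=\frac{(n-3)!}{5!}\vol(D).\]
This is transcendental, by Theorem~\ref{thm-volume} and the transcendence of $\pi$.

Define $v_{\lambda_1,\lambda_2}$ on the product by means of the preimages of $T_1$ and $T_2$. Since $\cO(1,\dots,1)$ is free, the formula of Theorem~\ref{thm-order} holds for $D_n$ as well.

Suppose that $\phi^*D_n=D^++D^-$ is a Zariski decomposition on a model $Y$. We claim that $v(\|D_n\|)=v(D^-)$ for every $v=v_{\lambda_1,\lambda_2}$. Each member of $|mD_n|$ pulls back to a divisor containing $mD^-$, so $v(\|D_n\|)\geq v(D^-)$. For the converse, write $\phi^*D_n$ as an ample $\QQ$-divisor plus an effective $\QQ$-divisor $G$. For $0<\varepsilon<1$, the divisor $\phi^*D_n-(1-\varepsilon)D^--\varepsilon G$ is ample. It stays ample when $D^-$ is replaced by a nearby effective $\QQ$-Cartier $\QQ$-divisor. Hence
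\[ v(\|D_n\|)\leq(1-\varepsilon)v(D^-)+\varepsilon v(G),\]
and the claim follows as $\varepsilon\to0$.

Now write $D^-$ as a real combination of very ample divisors on $Y$. For a very ample divisor $G'$ we have $v(G')=-\min_f v(f)$, where $f$ runs over a basis of $H^0(Y,G')\subset k(Y)$. For a fixed rational function $f$, the function $(\lambda_1,\lambda_2)\mapsto v_{\lambda_1,\lambda_2}(f)$ is read off from two Newton polygons, so it is piecewise linear with finitely many pieces. The same is then true of $v_{\lambda_1,\lambda_2}(D^-)$. In particular, $v_{r-2,r+1}(D^-)$ is an affine function of $r$ for large $r$. By Theorem~\ref{thm-order} it equals $4r-2-1/r$, a contradiction.

Finally, a big divisor with a finitely generated section ring has rational volume. So the section ring of $D_n$ is not finitely generated. \qed

\end{document}
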